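# Constant-Factor Algorithms for $k$-Means and Other Clustering Problems with Uniform Hard Capacities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time constant-factor approximation for $k$-means with uniform hard capacities in arbitrary metrics. It opens at most $k$ facilities and violates no capacity. To our knowledge, all published constant-factor algorithms for this problem relax a constraint, restrict the metric, or take superpolynomial time.

Our guarantee holds for every convex connection cost. Hence a single absolute constant works for all $\ell_p$ objectives and all ordered norms, from $k$-median to $k$-center. The proof reduces convex costs to the problem of rounding a vector to an integer one at minimum transportation cost.

## 1 Introduction

A hard capacity limits how much a selected object can serve, and cannot be raised by buying more copies. The basic example is vertex cover with hard capacities (VCHC), introduced by Chuzhoy and Naor [8]. Wong [24] and Kao [16] gave $f$-approximations on $f$-hypergraphs, and Wong asked whether beating $f$ is NP-hard. This now follows from work on ordinary vertex cover: from Karthik and Minzer [17] for $f\ge4$, and from [18, 22] for all $f$.

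In VCHC the number of selected vertices is the quantity approximated. Much less is known about its metric counterpart, where both this number and the capacities must be respected exactly.

We are given $n$ clients and a set of facilities in a metric $d$, together with integers $k$ and $u$. We must open at most $k$ distinct facilities and assign every client to one of them, with at most $u$ clients per facility. If client $j$ travels distance $d_j$, then capacitated $k$-median, $k$-means and $k$-center minimize $\sum_jd_j$, $\sum_jd_j^2$ and $\max_jd_j$ respectively. The case $n=ku$ is clustering into parts of equal size.

For $k$-center there is a 6-approximation [19]. For $k$-median the best published ratio is $O(\log k)$ [1]; see Dai and Li [13] for a recent account. That bound uses tree embeddings, which do not preserve squared distances.

### 1.1 Our contribution

**Theorem 1.** There are an absolute constant $C$ and a deterministic polynomial-time algorithm with the following guarantee. Given a feasible instance and a convex nondecreasing function $\varphi$ with $\varphi(0)=0$, it finds a feasible solution with
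$$\sum_j\varphi(d_j/C)\le\sum_j\varphi(d_j^*)$$
for the distances $d^*$ of every feasible solution.

Taking $\varphi(x)=x^2$ gives a $C^2$-approximation for capacitated $k$-means. Both $C$ and the exponent of the running time are very large.

| Authors | objective | approx. ratio | caveat |
|---|---|---|---|
| Khuller, Sussmann [19] | center | 6 | none |
| Adamczyk et al. [1] | median | $O(\log k)$ | none |
| Li [20]; Demirci, Li [14]; Dai, Li [13] | median | $O_\epsilon(1)$ | $1+\epsilon$ violation |
| Cohen-Addad, Li [11] | median, means | $3+\epsilon$, $9+\epsilon$ | time exponential in $k$ |
| This paper | means, all $\ell_p$, all ordered norms | $O(1)$ | none |

The proof has three parts.

- **Section 3 makes the cost linear.** With squared distances, a long trip can be replaced by a relay of short ones, provided there are clients along the way to displace. We build a graph in which such relays are always possible.
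- **Section 4 solves the linear problem.** Suppose that no facility of an expensive solution can be closed cheaply. Then this solution reveals how many facilities the optimum uses in most regions, and we use these counts to halve its cost.
- **Section 5 supplies the rounding tool.** It recovers an integer vector that has been perturbed by a cheap flow and by sparse noise.

### 1.2 Other related works

Better results are known in low dimension [9, 12], and capacitated $k$-center has a 9-approximation for non-uniform capacities [2].

We borrow several ideas. Section 3 uses radii in the style of Mettu and Plaxton [21], filtering [7], shifting along trees [2, 19], and Li's passage from soft to hard capacities [20]. Stability under deletion is due to Awasthi, Blum and Sheffet [4], and Cohen-Addad et al. [10] played it against solutions with a few extra facilities. Section 5 uses round-or-cut [3, 5] and a charging scheme in the spirit of moat growing [15].

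## 2 Preliminaries

All hidden constants are absolute. We write $N_r(A)$ for the set of points within distance $r$ of $A$. For a vector $v$, we write $v(A)$ for its sum over $A$ and $|v|_1$ for its $\ell_1$ norm.

**Convex costs.** We assume that $\varphi$ can be evaluated in polynomial time and that $u\le n$. Give each client mass $1/u$, so that a facility holds mass 1. Let $w(A)$ be the client mass in $A$. By integrality of flows it suffices to find a fractional assignment.

Moving mass $m$ over distance $\ell$ costs $m\varphi(\ell/a)$ *at dilation $a$*. Since
$$\varphi\Big(\frac{\ell+\ell'}{a+a'}\Big)\le\varphi(\ell/a)+\varphi(\ell'/a'),$$
composing two movements adds their costs and their dilations.

Fix an upper bound $B>0$ on the optimum cost at dilation 1. A movement is *cheap* if it costs $O(B)$ at dilation $O(1)$. For Theorem 1 it suffices to find a feasible solution with a cheap assignment. Indeed, we can try the powers of two for $B$, and convexity absorbs a constant factor into the dilation. If the optimum is 0, we take $B$ so small that every cheap integral assignment costs 0.

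**Linear costs.** Let $(V,\delta)$ be a finite metric. A flow $h$ on pairs of points has net outflow $\partial h$ and cost $c(h)=\sum_{ab}\delta(a,b)|h_{ab}|$. Let
$$\mathrm{Tr}(v)=\min\{c(h):\partial h\ge v\}$$
be the cost of shipping the positive part of $v$ into its negative part. If $v(V)\le0$, then by applying a flow for $v'$ and shipping what is left we get
$$\mathrm{Tr}(v)\le \mathrm{Tr}(v')+\mathrm{diam}(V)\,|v-v'|_1.\tag{1}$$

Now add a *ground* vertex $\bot$ joined to every point by an edge of length $\tau$. Let $\|v\|_\tau$ be the minimum cost of a flow whose net outflow on $V$ is $v$. By duality, $\|v\|_\tau$ is the maximum of $\langle\psi,v\rangle$ over 1-Lipschitz $\psi$ with $|\psi|\le\tau$. For integral $v$ there is an integral optimal flow. We write $\|v\|$ when $\tau=1$.

We use one approximation algorithm as a black box. Metric facility location with arbitrary opening costs, arbitrary hard capacities and splittable demands has a deterministic polynomial-time $O(1)$-approximation (Pál, Tardos and Wexler [23]).

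The next lemma says that thinly spread mass is of little help in transporting an integer vector. For a 1-Lipschitz $\chi:V\to[0,s]$, let
$$M_\chi(v)=\max\{\langle\psi,v\rangle:\ \psi\text{ is 1-Lipschitz},\ 0\le\psi\le\chi\}.$$

**Lemma 2.** Let $z$ be integral and $\mu\ge0$. If $\mu(N_{3s}(p))\le1/2$ whenever $\chi(p)>0$, then $M_\chi(z)\le2M_\chi(z-\mu)$.

*Proof.* By duality, $M_\chi(z)$ is the optimum of the following matching problem. Each positive unit $p$ of $z$ is either matched to a distinct negative unit, at their distance, or dropped, at cost $\chi(p)$. Let $c_p$ be the cost of $p$ in an optimal matching. Among the optimal $\psi$, choose one with the least sum. By complementary slackness, $\psi$ falls by $c_p$ from a matched $p$ to its partner, and $\psi(p)=c_p$ for a dropped $p$.

Fix $v$. Allow a step *up* from $a$ to $b$ when $\psi(b)-\psi(a)=\delta(a,b)$, and a step *down* from a positive unit to its partner. From $v$ we can reach a zero of $\psi$ or a dropped unit. Otherwise $z$ would have nonpositive sum on the reachable set, and we could lower $\psi$ there.

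Take a simple such path, and count a final dropped unit as a descent of $c_p$. The descents total at least $\psi(v)$. After descents totalling $D$, the ascents total at most $D+s$, so we are within $2D+s$ of $v$. Stopping when the descents first reach $\psi(v)\le s$ gives $\psi(v)\le\sum_{p\in N_{3s}(v)}c_p$. Hence $\langle\psi,\mu\rangle\le M_\chi(z)/2$, and the lemma follows. ∎

## 3 Constant-Factor Approximation for Convex Costs

We reduce Theorem 1 to the following statement, which is proved in Section 4. The integer vectors in it may have negative entries.

**Theorem 3.** Let $(V,\delta)$ be a finite metric, $y\ge0$ a rational vector, and $B>0$. Suppose some integer vector $O$ has $O(V)\le k$ and $\mathrm{Tr}(y-O)\le B$. In time polynomial in $k$ and the input size, we can find an integer vector $S$ with $S(V)\le k$ and $\mathrm{Tr}(y-S)=O(B)$.

A *token* is a facility of capacity 1 that may be placed at any point, possibly together with others. We work with tokens until the last step, and identify points at distance zero.

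**Rich balls.** Let $\tilde\varphi(x)=\varphi(x/4)$, and let $\lambda>0$ be a parameter. A ball $N_r(v)$ of client mass $m$ is *rich* if $m\ge1/5$ or $m\tilde\varphi(r)\ge\lambda$. Let $\hat\rho(v)$ be the least $r\in\{0\}\cup2^{\mathbb Z}$ for which $N_r(v)$ is rich, and put
$$\rho(v)=\min_x\big(\hat\rho(x)+d(x,v)\big).$$
Then $\rho$ is 1-Lipschitz and $N_{\rho(v)}(v)$ is rich. If $\rho(v)>0$, then $N_{\rho(v)/2}(v)$ is not rich. By convexity, doubling $\lambda$ at most doubles $\rho$.

**Hubs.** Scan the points by increasing $\rho$, and make $v$ a *hub* unless a hub already lies within $10\rho(v)$. Distinct hubs satisfy $d(c,c')>10\max(\rho(c),\rho(c'))$. Every $v$ has a hub $c(v)$ with $d(v,c(v))\le10\rho(v)$ and $\rho(c(v))\le\rho(v)$. These facts imply, for every hub $c$,
$$d(v,c)\le4\rho(c)\ \Longrightarrow\ \rho(v)\ge0.6\rho(c).\tag{2}$$
A hub $c$ is *thin* if $w(N_{\rho(c)}(c))<1/5$.

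**Sites.** Let $s(v)$ be the least radius with $w(N_{s(v)}(v))\ge\frac23w(N_{\rho(v)/10}(v))$. Scan the points by increasing $s$, and make $v$ a *site* unless a site already lies within $\rho(v)/100$. Let $\Pi$ be the set of sites. Every $v$ has a site $\pi$ within $\rho(v)/100$ with $s(\pi)\le s(v)$. Distinct sites satisfy $d(\pi,\pi')\ge\max(\rho(\pi),\rho(\pi'))/101$.

**The graph.** The graph $H$ has separate vertices for hubs and sites. Its edges have the following *nominal lengths*.

- Any two hubs $c,c'$ are joined, with nominal length $d(c,c')$.
- A site within $3\rho(c)$ of a hub $c$ is an *inner site* of $c$. It is joined to $c$, with nominal length $\rho(c)$.
- Every other site $\pi$ is joined to $c(\pi)$, with nominal length $\rho(\pi)$.

Every hub has an inner site. Every edge at $c$ has nominal length at least $\rho(c)$. The ends of an edge are within 10 times its nominal length of each other. An edge of nominal length $\ell$ has *cost* $\varphi(\ell/a)$, where $a$ is a sufficiently large constant.

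**Algorithm.** Run the following for each $\lambda=4B/2^i$ with $1\le2^i\le2k$, and keep the best result.

1. Move each client to its nearest site.
2. For each thin hub, add fictitious mass $1/5$ at its inner site of largest client mass. Let $y$ be the resulting mass vector.
3. Apply Theorem 3 to $y$ in the shortest-path metric given by the edge costs of $H$.
4. Convert the result to at most $k$ tokens (Lemma 6).
5. Replace the tokens by facilities (proof of Theorem 1).

After step 2, the inner sites of every hub carry total mass at least $1/5$.

**Analysis.** View the facilities of an optimal solution as tokens. Token $o$ has load $q(o)$, and its clients pay $\kappa(o)$ in total. Call $o$ *light* if $\rho(o)>0$, $q(o)\le2/5$ and $q(o)\tilde\varphi(\rho(o)/2)\le2\lambda$. If $o$ is not light and $\rho(o)>0$, then at most half of its load comes from the non-rich ball $N_{\rho(o)/2}(o)$. Hence
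$$q(o)\,\varphi(\rho(o)/2)\le2\kappa(o)\qquad\text{if $o$ is not light.}\tag{3}$$

Tokens $o,o'$ are *close* if $d(o,o')\le\frac12\min(\rho(o),\rho(o'))$. Let $g(\lambda)$ be the maximum number of disjoint close pairs of light tokens. We analyze the largest tried $\lambda$ with $g(\lambda)\le4B/\lambda$. It exists because $g\le k$.

**Lemma 4.** Step 1 is cheap.

*Proof.* Take $g(\lambda)$ disjoint close pairs of light tokens, and let $L$ be the set of remaining light tokens. No two members of $L$ are close. Charge a client $j$ with token $o'$ the amount $p_j=\tilde\varphi(d(j,o'))$, plus $\tilde\varphi(\rho(o')/2)$ if $o'\notin L$. By (3) and the choice of $\lambda$, the charges weighted by mass total $O(B)$.

It suffices to show that $\sum_oq(o)\tilde\varphi(d(o,\Pi)/2)=O(B)$. Since $d(o,\Pi)\le\rho(o)/100$, the charges cover the tokens outside $L$.

For $o\in L$, let $U_o$ be the open ball of radius $\rho(o)/6$ around $o$. These balls are disjoint, because $d(o,o')>\max(\rho(o),\rho(o'))/3$ on $L$.

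Every client $j\in U_o$ has $p_j\ge\tilde\varphi(d(j,o))$. This is clear if its token $o'$ equals $o$ or is at distance at least $\rho(o)/6$ from $j$. Otherwise $d(o,o')<\rho(o)/3$ and $\rho(o')>2\rho(o)/3$. Then $o'$ is close to $o$, so $o'\notin L$ and the second part of the charge suffices.

Let $W=w(N_{\rho(o)/100}(o))$. Clients of $o$ outside this ball are charged at least $\tilde\varphi(d(o,\Pi))$ each. It is therefore enough to find mass $W/4$ in $U_o$ at distance at least $d(o,\Pi)/2$ from $o$.

This is immediate if $w(U_o)\ge5W/4$. Otherwise take a site $\pi$ within $\rho(o)/100$ of $o$ with $s(\pi)\le s(o)$. The balls $N_{s(o)}(o)$ and $N_{s(\pi)}(\pi)$ lie in $U_o$ and each has mass at least $2W/3$, so they meet. Thus $d(o,\Pi)\le2s(o)$. By minimality of $s(o)$, mass at least $W/3$ in $N_{\rho(o)/10}(o)$ is at distance at least $s(o)$ from $o$. ∎

**Lemma 5.** The instance in step 3 has a solution of cost $O(B)$ with at most $k$ tokens.

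*Proof.* Call a thin hub $c$ *bad* if no token lies within $2\rho(c)$ of it, or if some token of load above $2/5$ lies within $4\rho(c)$ of it. In the first case, the clients in $N_{\rho(c)}(c)$ pay at least $\lambda$. In the second, (2) and (3) show that this token has $\kappa(o)\ge\tilde\varphi(\rho(c))/5\ge\lambda$. So the number $b$ of bad hubs is at most $2B/\lambda$. For every other thin hub $c$, choose a token within $2\rho(c)$ as its *anchor*.

We first free $b$ tokens. If $b>0$ then $\lambda<4B$, so $g(2\lambda)>2B/\lambda\ge b$. Take $b$ disjoint pairs that are light and close for the parameter $2\lambda$.

No such pair consists of two anchors. Anchors of $c$ and $c'$ are more than $6\max(\rho(c),\rho(c'))$ apart, whereas a token close to the anchor of $c$ is within $3\rho(c)$ of it. Merge each pair into one of its tokens, keeping the anchor if there is one. This costs at most $4\lambda b\le8B$ at dilation 4, and the merged loads are at most $4/5$.

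Now move each token to its nearest site. If $j$ is assigned to $o$, their sites are within $2d(j,\Pi)+2d(j,o)$. Distinct sites $\pi,\pi'$ are joined in $H$ by at most three edges, each of nominal length $O(d(\pi,\pi'))$. By Lemma 4, for large enough $a$ the real clients can be routed in $H$ at cost $O(B)$.

It remains to serve the fictitious mass of each thin hub $c$, which sits at a site $\pi^*$. If $c$ is bad, put a freed token at $\pi^*$. Otherwise the anchor is now at an inner site of $c$. All tokens at these inner sites came from within $4\rho(c)$ of $c$, so their loads are at most $4/5$. Any one of them located at $\pi^*$ can take the fictitious mass.

If $\pi^*$ has no token, move one there from another inner site $\pi$. Its load is at most the client mass at $\pi$ plus the mass routed to $\pi$ through $c$. The client mass at $\pi^*$ is at least that at $\pi$, and all of it was routed along the edge $\pi^*c$. The edges $\pi c$ and $\pi^*c$ have equal cost, so these moves at most triple the total. ∎

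**Lemma 6.** From the output of step 3 we can compute at most $k$ tokens and a cheap movement of $y$ into them.

*Proof.* Let $S$ be the output. Add its unused capacity to $y$ as further fictitious mass. Then $S=y-\partial h$ for a flow $h$ in $H$ of cost $O(B)$, which we may take to have acyclic support.

Merge each hub with its inner sites into a *block*, of mass at least $1/5$. The edges between hubs that carry flow, together with the edges to the remaining sites, form a forest. Root each tree at a block. Below we change flows by integers and let the token counts change accordingly. Their sum is preserved.

*Reducing the flow.* Replace the flow on each forest edge by its fractional part, in the same direction. We require every vertex of the forest to have a nonnegative count, and a positive count if it receives flow from its parent. At a site this is automatic, since its count is an integer, its mass is nonnegative, and its edge carries less than 1.

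Process the blocks from the top down. If a block is $N\ge1$ tokens short, it sends at least $N-4/5$ to its children. Each edge carries less than 1, so there are at least $N$ such edges. On the $N$ cheapest, replace the downward flow $x$ by an upward flow $1-x$. This repairs the block, and adds at most five times the cost of its downward flows. The final flow $h'$ costs $O(B)$.

*Moving the mass.* At each vertex, mass arriving from the parent goes directly to the tokens there. The vertex's own mass and the mass arriving from its children form a pool. The part of the pool that has crossed the fewest edges supplies the upward flow. The rest supplies the downward flows and fills the tokens.

By induction from the leaves, for every integer $t\ge0$ an upward flow of amount $x$ contains at least $\min(x,t/5)$ mass that has so far crossed fewer than $t$ edges. So every particle crosses at most five edges upward and one downward. A particle that crosses an edge travels at most 70 times the largest nominal length on its path, including the distances inside its first and last blocks. This movement is therefore cheap.

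*Inside a block.* Let $\Phi$ be the total amount of $h$ and $h'$ on edges at its hub $c$. On the block we have $|S-y|_1\le2\Phi$, and the new token count differs from the mass by at most $\Phi$. Set the negative entries of $S$ to zero, and then add or remove tokens to reach the new count. The resulting vector is within $O(\Phi)$ of $y$ in $\ell_1$.

Hence all but $O(\Phi)$ of the block's mass can stay in place. Mass that moves within the block travels at most $6\rho(c)$. Every edge at $c$ costs at least $\varphi(\rho(c)/a)$, so these moves are cheap in total. ∎

*Proof of Theorem 1.* Lemmas 4–6 give a cheap assignment of the real clients to at most $k$ tokens. We finish as in Li [20].

Consider the transportation problem that sends the loads of the tokens to the set of all facilities, each of capacity 1. Going back to the clients and then following the optimal assignment is a cheap solution. Compute an optimal extreme point at that dilation.

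Its support is a forest. Each tree contains at most one facility that is not full, since otherwise flow could be shifted in either direction along the path between two of them. Thus a tree of total load $q$ has $\lceil q\rceil$ facilities and at least $\lceil q\rceil$ tokens. At most $k$ facilities are used, and the composed assignment is cheap. ∎

**Norms.** Taking $\varphi(x)=x^p$, or a piecewise linear approximation of it, handles $\ell_p$ with a ratio independent of $p$.

An ordered norm has the form $\mathcal N=\sum_\ell a_\ell\mathrm{Top}_\ell$ with $a_\ell\ge0$, where $\mathrm{Top}_\ell$ sums the $\ell$ largest entries. We use the standard guessing of thresholds (see [6]). At a loss of a factor 2, only powers of two occur as $\ell$.

Let $d^*_1\ge d^*_2\ge\cdots$ be the optimal distances. Let $t_\ell$ be $\max(d_\ell^*,d_1^*/n)$, rounded up to a power of two if it is nonzero. There are polynomially many such nonincreasing sequences, so we can guess it. Theorem 1 with $\varphi(x)=\sum_\ell a_\ell(x-t_\ell)^+$ gives
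$$\mathcal N(d/C)\le\sum_\ell a_\ell\,\ell\, t_\ell+\sum_j\varphi(d_j/C)\le3\,\mathcal N(d^*).$$

## 4 Solving the Linear Problem via Stable Solutions

We now prove Theorem 3. Write $\mathrm{cost}(S)=\mathrm{Tr}(y-S)$. Call a vector $\nu$ *sparse* if $|\nu|(N_1(v))\le\epsilon_0$ for every $v$, where $1/\epsilon_0$ is a large integer constant. We use the following result from Section 5.

**Theorem 7.** Given a finite metric, a rational vector $y$, $\tau\in(0,1]$ and $\beta>0$, we can find in polynomial time an integer vector $T$ with the following property. If $z$ is integral, $\nu$ is sparse and $\|y-z-\nu\|_\tau\le\beta$, then $\|T-z\|_\tau=O(\beta)$.

### 4.1 Regions of a stable solution

A *decrement* lowers one entry of $S$ by 1. We call $S$ *$\lambda$-stable* if every decrement raises its cost by at least $\lambda$.

Fix a $\lambda$-stable $S$ of finite cost $X$, where $\lambda>0$. Put $\epsilon_1=\epsilon_0/2$ and $\Delta=300/\epsilon_1$, and scale the metric so that $\lambda=2\Delta$. Write
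$$S=y-\partial f+\omega,\qquad c(f)=X,\quad\omega\ge0.$$
We call $\omega$ the *slack*. By stability, shipping one unit from any point into the slack costs at least $2\Delta$.

**Cores.** A point $v$ is *heavy* if $\omega(N_{10}(v))>\epsilon_1$. Link heavy points at distance at most 100, and call the components *cores*.

A core has diameter at most $\Delta$. Otherwise, walking along it from a suitable point, we would meet $1/\epsilon_1$ heavy points whose balls of radius 10 are disjoint and lie within distance $\Delta$ of the start. These balls hold a unit of slack, contradicting stability.

For a core $K$, let $R$ be one third of the distance to the nearest other core. If there is none, let $R=\max(100,\mathrm{diam}(V),D)$, where $D$ is the denominator of $y(V)$. The sets $N_R(K)$ are disjoint. Put
$$G=\int_0^R\big(1-\omega(N_t(K))\big)^+\,dt.$$

We claim that $G\ge\epsilon_1$. Suppose not, and ship one unit from a point of $K$ into the slack in $N_R(K)$, using the slack nearest to $K$ first. The amount left over is at most $G/R<\epsilon_1$. If $K$ is the only core, this amount is a multiple of $1/D$ and hence zero. Otherwise it fits in the ball of a heavy point of the nearest core, which lies within $4R$ of $K$ and outside $N_R(K)$. The total cost is at most $\Delta+5G<2\Delta$, a contradiction.

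**Regions.** For each core, draw $t\in[0,R]$ with density $p(t)=(1-\omega(N_t(K)))^+/G$, and call $Z=N_t(K)$ a *region*. Almost surely $\omega(Z)<1$. Also $\mathrm{diam}(Z)=O(1+t)$. We use the same random quantile for all cores, so there are only polynomially many outcomes. Let $Y$ be the set of points outside all regions.

For a flow $h$, let $A_Z(h)$ be the cost of $h$ on pairs inside $Z$, plus $1+t$ times the amount of $h$ on pairs with exactly one end in $Z$.

Let $O=y-\partial f^\circ+\omega^\circ$ be any integer vector, with $\omega^\circ\ge0$ and $c(f^\circ)=\mathrm{cost}(O)$. Put
$$z=O-S=\partial(f-f^\circ)+\omega^\circ-\omega.\tag{4}$$

**Lemma 8.** Every flow $h$ has $\mathbb E\sum_ZA_Z(h)=O(c(h))$. Moreover,
$$\mathbb E\sum_Z(-z(Z))^+=O(X+\mathrm{cost}(O)).$$

*Proof.* The density is nonincreasing, so $p(t)\le\min(1/t,1/\epsilon_1)$ and $(1+t)p(t)=O(1)$. A pair $ab$ can be cut by the regions of at most two cores. For each of them it is cut only for $t$ in an interval of length at most $\delta(a,b)$. This proves the first claim.

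If $z(Z)=-m\le-1$, then by (4) the amount of $f-f^\circ$ crossing the boundary of $Z$ is at least $m-\omega(Z)\ge mGp(t)$. Integrating over $t$ and summing over the cores proves the second claim. ∎

Let $e=(\partial(f-f^\circ))|_Y$ and $a=\|e\|$. Then $a\le X+\mathrm{cost}(O)+\sum_Z(A_Z(f)+A_Z(f^\circ))$.

**Lemma 9.** We have $z(Y)\ge-2a$. Moreover, $\omega^\circ|_Y$ is the sum of a sparse vector and a nonnegative vector of mass $O(a+|z(Y)|)$.

*Proof.* Restrict everything to $Y$. No point is heavy, so $\omega$ has mass at most $\epsilon_1$ on every ball of radius 5. Lemma 2 with $\chi\equiv1$ gives
$$M_1(-z)\le2M_1(-e-\omega^\circ)\le2a.$$
Testing with the constant 1 gives $z(Y)\ge-2a$. Testing with $(1-\psi)/2$, for 1-Lipschitz $\psi$ with $|\psi|\le1$, gives $\|z\|\le z(Y)+4a$.

Let $P=\{v:\omega^\circ(N_2(v))>\epsilon_0\}$. The restriction of $\omega^\circ$ to $Y\setminus P$ is sparse. Take a maximal $J\subseteq P$ with pairwise distances above 4, and let $\psi=\min(1,(5-\delta(\cdot,J))^+)$. Then
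$$\langle\psi,\omega^\circ\rangle\ge\max(\omega^\circ(P),\,\epsilon_0|J|),\qquad\langle\psi,\omega\rangle\le\epsilon_0|J|/2.$$
Hence $\omega^\circ(P)\le2\langle\psi,\omega^\circ-\omega\rangle\le2(\|z\|+a)$. ∎

### 4.2 Algorithm

The next two lemmas are stated in the unscaled metric.

**Lemma 10.** There is a constant $\kappa$ such that, whenever $S$ and $O$ have finite cost and $S(V)>O(V)$, some decrement raises $\mathrm{cost}(S)$ by at most
$$\kappa\,\frac{\mathrm{cost}(S)+\mathrm{cost}(O)}{S(V)-O(V)}.$$

*Proof.* If $S$ is $\lambda$-stable, then Lemmas 8 and 9 give $S(V)-O(V)=O((\mathrm{cost}(S)+\mathrm{cost}(O))/\lambda)$. ∎

**Lemma 11.** Under the hypothesis of Theorem 3, given a $\lambda$-stable $S$ of cost $X$, we can find an integer vector $S'$ with $\mathrm{cost}(S')=O(B)$ and
$$S'(V)\le k+O\Big(1+\frac{X+B}{\lambda}+(k-S(V))^+\Big).$$

*Proof.* Scale as above, and let $O$ be the vector in Theorem 3. Put $\sigma=1+X+B+(k-S(V))^+$ and $\tau=B/\sigma\le1$. We try all outcomes for the regions.

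Define
$$a_Z=|z(Z)|+A_Z(f)+A_Z(f^\circ),\qquad b_Z=A_Z(f^\circ)+\tau a_Z+\tau/|V|.$$
We have $z(V)\le\sigma$. By Lemmas 8 and 9 and Markov's inequality, some outcome therefore satisfies
$$a+|z(Y)|+\sum_Za_Z=O(\sigma),\qquad\sum_Zb_Z=O(B).$$
Fix it. By (4), $\omega^\circ(Z)\le1+a_Z$. So for every $\tau'>0$,
$$\|(y-O)|_Z\|_{\tau'}\le A_Z(f^\circ)+\tau'(1+a_Z).\tag{5}$$

*Outside the regions.* By Lemma 9, $(y-O)|_Y$ is within $O(B)$ of a sparse vector in $\|\cdot\|_\tau$. Theorem 7 gives an integer vector $T_Y$ on $Y$ with $\|T_Y-O|_Y\|_\tau=O(B)$.

*Inside a region.* Fix a point $c\in Z$. For an integer vector $T$ on $Z$ with $T(Z)=S(Z)$, define the *local cost*
$$c_Z(T)=\mathrm{Tr}\big(y|_Z-T-(y(Z)-S(Z))^+\mathbf 1_c\big).$$

Suppose that $z(Z)=0$. Let $\gamma$ be the net outflow on $Z$ of the part of $f^\circ$ that crosses the boundary of $Z$. Then $y|_Z-T-\gamma$ has sum $-\omega^\circ(Z)\le0$, and in particular $y(Z)-S(Z)\le|\gamma|_1$. Applying (1) inside $Z$ gives
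$$\big|c_Z(T)-\mathrm{Tr}(y|_Z-T-\gamma)\big|=O(A_Z(f^\circ)).\tag{6}$$
In particular, $c_Z(O|_Z)=O(A_Z(f^\circ))$.

For each $\tau'=\tau/2^i\ge\tau/(2|V|)$ with $i\ge0$, run Theorem 7 on $y|_Z$ with parameters $\tau'$ and $\beta=3\tau'$. Try all ways of adding and removing a sufficiently large constant number of units so that the sum becomes $S(Z)$. Let $T_Z^1$ be the candidate of least local cost. If there is no candidate, regard this cost as infinite. We claim that
$$\min(\tau,c_Z(T_Z^1))=O(b_Z).\tag{7}$$

This is clear if $a_Z\ge1$ or $A_Z(f^\circ)\ge\tau$. Otherwise $z(Z)=0$, and some tried $\tau'$ satisfies $A_Z(f^\circ)\le\tau'\le2b_Z$. By (5), the output for this $\tau'$ is within $O(\tau')$ of $O|_Z$ in $\|\cdot\|_{\tau'}$. An integral optimal flow between them uses the ground only $O(1)$ times. Correcting those units gives a candidate that differs from $O|_Z$ by a flow of cost $O(\tau')$ inside $Z$. This proves (7).

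If $c_Z(T_Z^1)\le\tau$, set $T_Z=T_Z^1$. Otherwise run Theorem 7 on $y|_Z$ with parameter $\tau$ and $\beta=\tau,2\tau,4\tau,\dots$, until $\beta\ge\tau y(Z)$. Let $T_Z$ be the output nearest to $y|_Z$ in $\|\cdot\|_\tau$.

*Combining the pieces.* Let $T=T_Y+\sum_ZT_Z$. Call $Z$ *good* if $z(Z)=0$ and $c_Z(T_Z^1)\le\tau$. Obtain $O'$ from $O$ by replacing $O|_Z$ with $T_Z$ on every good region. Then $O'(V)\le k$, and $\mathrm{cost}(O')=O(B)$ by (6) and (7).

If $Z$ is not good, then $\tau=O(b_Z)$, because $a_Z\ge1$ or by (7). We also have $\|y|_Z-T_Z\|_\tau=O(b_Z)$. When $T_Z=T_Z^1$, this follows from $c_Z(T_Z)\le\tau$ and $|y(Z)-S(Z)|\le1+a_Z$. Otherwise it follows from (5) and Theorem 7. Using (5) again and summing, we get
$$\|T-O'\|_\tau=O(B).$$

An integral optimal flow for $T-O'$ uses the ground $O(\sigma)$ times. Hence $T(V)\le k+O(\sigma)$, and adding $O(\sigma)$ suitable units to $T$ brings its cost down to $O(B)$.

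Choosing these units is a capacitated facility location problem. The demands are $(y-T)^+$, the capacities $(T-y)^+$ are free, and $O(\sigma)$ facilities of capacity 1 and price $\tau$ are available at every point. Its optimum is $O(B)$. The algorithm of [23] therefore adds $O(\sigma)$ units and reaches cost $O(B)$. ∎

We apply Lemma 11 only with $\sigma=O(k)$, so it runs in polynomial time.

*Proof of Theorem 3.* Start with $k$ units at one point. We show how to turn any $S$ with $S(V)=k$ and cost $X\ge B$ into a vector of sum $k$ and cost $O(B)+X/5$. Polynomially many repetitions then prove the theorem.

For $s=1,2,4,\dots$, start afresh from $S$ and try to make $s$ successive decrements, each raising the cost by less than $X/s$. Let $s=O(k)$ be the first value for which we get stuck. We then hold an $(X/s)$-stable vector of cost at most $2X$ and sum above $k-s$. Lemma 11 gives $S'$ of cost $O(B)$ whose *excess* $S'(V)-k$ is at most $O(s)$. Apply cheapest decrements to $S'$ until its sum is at most $k$, and add units if the sum is below $k$.

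Choose a constant $\eta\in(0,1)$ with $e^{2\kappa\eta}\le1.1$. While the excess is $m>\eta s$, apply Lemma 10 with the vector $O$ of the hypothesis. Each decrement multiplies $\mathrm{cost}+B$ by at most $1+\kappa/m$. The sum of $1/m$ over this range is $O(1)$, so the cost remains $O(B)$.

At most $\eta s$ decrements are left. If there are any, then $s>1$, and the successful attempt for $s/2$ produced a vector of sum $k-s/2$ and cost at most $2X$. Apply Lemma 10 with this vector. Each remaining decrement multiplies $\mathrm{cost}+2X$ by at most $1+2\kappa/s$. The final cost is at most $1.1(O(B)+2X)-2X=O(B)+X/5$. ∎

## 5 Recovering an Integer Vector via Round-or-Cut

It remains to prove Theorem 7. Scaling the metric by $1/\tau$ preserves sparsity, so assume $\tau=1$. Let $\Gamma$ be the complete graph on $V$ together with the ground edges. We view its edges as line segments, so a neighborhood may contain part of an edge.

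### 5.1 LP relaxation and algorithm

Call a flow $h$ in $\Gamma$ *admissible* if $y-\partial h$ is integral on $V$. We search over edge weights $x=x'+\xi$ with $x',\xi\ge0$, where $\xi$ is supported on ground edges and indexed by $V$, subject to
$$\sum_e\mathrm{len}(e)\,x'_e\le2\beta,\qquad \xi(N_1(v))\le2\epsilon_0\quad\text{for all }v\in V.$$
If $z$ and $\nu$ as in Theorem 7 exist, then for some admissible $h$ the points with $x\ge|h|$ contain a box of volume $2^{-\mathrm{poly}}$.

A *cut* is an inequality $\langle\alpha,x\rangle\ge\alpha_0$, with $\alpha\ge0$, that holds for $x=|h|$ whenever $h$ is admissible. Given $x$, we will find either a violated cut or a decomposition
$$y=T+\nu'+v',\tag{8}$$
where $T$ is integral, $\|v'\|=O(\beta)$, and $|\nu'|$ has mass at most $1/3$ on every ball of radius $10^{-6}$. The ellipsoid method then produces (8) in polynomial time whenever $z$ and $\nu$ exist.

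**Algorithm.** Fix $x$. Let $\mathrm{vol}$ be the measure with density $x_e$ along edge $e$, and let $\epsilon=10^{-5}$. Hidden constants in this section do not depend on $\epsilon_0$.

We maintain a graph $G$ obtained from $\Gamma$ by contracting sets to points. Its vertices other than $\bot$ are *nodes*. Each node $K$ has a *radius* $r_K$ and a *root* in $V\cap K$. Initially the nodes are the points of $V$, with radius 0. Some nodes are *seeds*. Distances and neighborhoods below are taken in the current $G$.

There is one round for each power of ten $r$, in increasing order. We start below $1/1000$ of the shortest edge length and end at $10^{-3}$.

1. While some node $v$ has $\mathrm{vol}(N_r(v))\ge\epsilon r$ and is farther than $2r$ from all seeds, make it a seed. Set $b_v=r$, or $b_v=0$ in the first round.
2. Link seeds at distance at most $30r$, and call the components *groups*. The *band* of a group $W$ is $N_{10r}(W)\setminus N_{4r}(W)$.
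3. For each group $W$ whose band has volume at most $\epsilon r$, choose $\rho\in[4r,10r]$ maximizing $\mathrm{vol}(N_\rho(W))-\epsilon\rho$. Contract $N_\rho(W)$ to a node of radius $r$, whose root is the root of a seed in $W$. The seeds of $W$ disappear. The other groups *survive*.

The function in step 3 is piecewise linear, and we take $\rho$ at a breakpoint or an endpoint. Maximality gives $\rho\le5r$. It also shows that, when created, the new node $K$ satisfies
$$\mathrm{vol}(N_s(K))\le\epsilon s\qquad\text{for all }s\le5r.\tag{9}$$
In particular, its $x$-degree is at most $\epsilon$.

### 5.2 Analysis

After step 1 of round $r$, define the 1-Lipschitz function
$$t(p)=\min\Big(r,\ \min_{\text{seeds }v}\big(\mathrm{dist}(p,v)+b_v\big)\Big).$$

**Lemma 12.** Every node $K$ has $r_K\le t(K)$, and $\mathrm{vol}(N_s(K))\le10\epsilon s$ for all $s<t(K)/30$.

*Proof.* A seed created after $K$ has $b_v\ge r_K$. A seed that remains when $K$ is created is farther than $25r_K$ from $K$. It stays so, because every later contraction also takes place farther than $25r_K$ from it. This proves the first claim.

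For the second, we maintain the following invariant. If $s\le r$ and $\mathrm{vol}(N_s(K))>10\epsilon s$, then some seed $v$ has $\mathrm{dist}(K,v)+b_v\le\min(30s,3r)$.

In the first round such a $K$ is itself a seed. In later rounds, step 1 gives the invariant for $r/10<s\le r$, and smaller values of $s$ are inherited.

Now consider contracting $N_\rho(W)$. A ball of radius $s\le r$ that contains the new node has volume at most $2\epsilon s$, by (9). Any other ball is unchanged. Its center is farther than $4r$ from $W$, so the seed given by the invariant is not in $W$ and is still present. ∎

Let $U$ be the total volume of all contracted sets, plus the volume within $10r$ of the seeds at the end. We *buy* a set $F$ of edges of $\Gamma$ as we go. Write $\delta_F$ for distance in $\Gamma$ when bought edges have length zero.

**Lemma 13.** We can buy edges so that the following hold.

(a) The roots of the seeds of each group are connected in $F$.

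(b) Every point of a node $K$ is within $\delta_F$-distance $10r_K$ of its root.

(c) Suppose we are given a path in $G$ of length $\ell\le100s$ whose nodes have radius at most $s$, where $s\le6r$. We can ensure that every point of its first node is within $\delta_F$-distance $\ell+40s$ of every point of its last node.

The length of $F$, the sum of all radii, and the number of groups surviving the last round are all $O(U)$.

*Proof.* Associate with each new seed its ball $N_r(v)$, and with each group surviving a round its band in that round. Each of these sets has volume at least $\epsilon r$ and is eventually counted in $U$.

These sets are disjoint. Earlier ones are either contracted already or lie within $r$ of an earlier seed. A new ball is farther than $r$ from all earlier seeds, and a new band is farther than $4r$ from all seeds. Bands of different groups in one round are disjoint.

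In round $r$, the number of contractions and the number of links needed to form the groups are each at most the number of new seeds plus the number of groups that survived the previous round. So $O(U)$ suffices to pay $O(r)$ for each of them. This bounds the sum of the radii. The bands of the last round bound the number of final survivors.

For (c), assume (b) for the existing nodes. Let the *width* of a component of $F$ be the largest radius of any node ever rooted in it. Use the sum of the widths as a potential. Its total increase is at most the sum of the radii.

Shortcut the given path so that it enters and leaves each component at most once. Let $\Sigma$ be the sum of $\min(s,\text{width})$ over the components it visits. By (b), its $\delta_F$-length, including both end nodes, is at most $\ell+20\Sigma$. If $\Sigma\le2s$, we are done.

Otherwise buy the connections between consecutive components, at cost $\ell+20\Sigma=O(\Sigma)$. The potential falls by at least $\Sigma-s\ge\Sigma/2$, which pays for them. Points of the two end nodes are now within $20s$ of each other.

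For (a), apply (c) with $s=r$ to each needed link, and then buy the resulting path of length $O(r)$.

For (b), note that all nodes within $10r$ of a group come from earlier rounds, so their radii are at most $r/10$. Before contracting $N_\rho(W)$, apply (c) with $s=r/10$ to a shortest path from each of its nodes to $W$. Every point of the set is then within $5r+4r$ of the root. ∎

No ground edge is bought here, since each connection has $\delta_F$-length below 1. By (b), $\bot$ stays at distance at least $0.99$ from every node.

For a node $K$, let its *residue* $e_K$ be $y(K\cap V)$ minus the nearest integer. The next lemma uses $x$ to cancel most of the residues.

**Lemma 14.** In the current $G$, we can find either a violated cut or a flow $g$ with $|g|\le6x$ whose remainder $m=e-\partial g$ satisfies the following.

(a) $|m|(N_{t(v)/200}(v))\le1/4$ for every node $v$ with $t(v)>0$.

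(b) $\sum_{v\in N_{5r}(W)}t(v)|m_v|=O(\mathrm{vol}(N_{10r}(W)))$ for every group $W$.

*Proof.* First check that every node $v$ has $x$-degree at least $|e_v|$. These inequalities are cuts.

Choose $g$ with $|g|\le6x$ minimizing $|m|_1$. We treat the positive part of $m$; the negative part is symmetric. Let $A$ be the set reachable from $\{m>0\}$ in the residual graph. It contains neither $\bot$ nor a node with $m<0$, and every edge leaving it is saturated.

For $v\in A$, let $x^{\rm out}_v$ be the weight of the edges from $v$ that leave $A$, and put $\mu_v=m_v+6x^{\rm out}_v$. Put $\mu=0$ outside $A$. Then $\mu\ge m^+$.

*Claim.* Let $P$ be a set of nodes and $s\le r$. Suppose $\mu(N_{3s}(p))\le1/2$ for all nodes $p\in N_{2s}(P)$. Then we find a violated cut, or
$$s\,\mu(P)\le42\,\mathrm{vol}(N_{3s}(P)).\tag{10}$$

To prove the claim, let $\chi=\min(s,(2s-\mathrm{dist}(\cdot,P))^+)$. Let $\ell_e=\min(\mathrm{len}(e),s)$ if $e$ has an end in $N_{2s}(P)$, and $\ell_e=0$ otherwise.

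For admissible $h$, the vector $\zeta=(e-\partial h)|_A$ is integral. The difference $\zeta-\mu$ is the net outflow of $g-h$ on edges inside $A$, minus the outflow of $h$ on edges leaving $A$. So every 1-Lipschitz $\psi$ with $0\le\psi\le\chi$ satisfies
$$|\langle\psi,\zeta-\mu\rangle|\le E:=\langle\ell,6x+|h|\rangle+\langle\chi,|h|^{\rm out}\rangle.$$
Lemma 2 gives $\langle\chi,\zeta\rangle\le2E$, and therefore $\langle\chi,\mu\rangle\le3E$.

Regard the current $x$ and $\mu$ as constants. Then the last inequality is a cut in the variable $|h|$. If $x$ satisfies it, then $6x^{\rm out}\le\mu$ gives
$$\langle\chi,\mu\rangle\le21\langle\ell,x\rangle+\tfrac12\langle\chi,\mu\rangle.$$
This implies (10) and proves the claim.

We now show by induction over powers of two $s$ that
$$\mu(N_{3s}(v))\le1/8\qquad\text{whenever }t(v)\ge300s.\tag{11}$$
For tiny $s$ the ball contains only the node $v$. Its degree is at most $10\epsilon$ by Lemma 12, so $\mu_v\le130\epsilon$.

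To pass from $s$ to $2s$, suppose $t(v)\ge600s$ and apply the claim to the nodes of $N_{6s}(v)$. Its hypothesis holds by induction. Lemma 12 then gives $\mu(N_{6s}(v))\le42\cdot90\epsilon<1/8$. This proves (11). Applying it to both signs gives (a).

For (b), apply the claim to the sets $P_s$ of nodes $v\in N_{5r}(W)$ with $302s\le t(v)<604s$. On $N_{3s}(P_s)$ we have $299s\le t\le607s$. These neighborhoods therefore have bounded overlap, and they lie in $N_{10r}(W)$. Summing (10) proves (b). Only polynomially many cuts were checked. ∎

**Lemma 15.** If no violated cut is found, we obtain a decomposition (8).

*Proof.* We ship mass so that, up to an integer vector, the residue of every node always sits at its root. We measure shipping cost in $\delta_F$. Shipping along an edge $KK'$ of $G$, from root to root, costs at most its length plus $10r_K+10r_{K'}$ per unit.

*At a contraction.* Just before contracting $N_\rho(W)$, apply Lemma 14. Collect the residues in this set at the new root as follows.

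- Ship $g$ along the edges that lie entirely in the set. A node of positive radius has degree at most $\epsilon$. So the cost is $O(\mathrm{vol}(N_\rho(W))+\sum_Kr_K)$, where $K$ ranges over the nodes being absorbed.
- The values of $g$ on the other edges at these nodes total at most $6\epsilon$ in absolute value, by (9). Ship these amounts to the new root, at cost $O(r)$.
- Ship each remainder $m_v$ to $W$. We have $\mathrm{dist}(v,W)\le5t(v)$. By Lemma 12, the nodes on a shortest path have radius at most $6t(v)$. So Lemma 13(c) makes the cost $O(t(v))$ per unit. By Lemma 14(b) the total is $O(\mathrm{vol}(N_\rho(W))+r)$.

Each node is absorbed at most once, so all contractions together cost $O(U)$.

*At the end.* Apply Lemma 14 once more, and ship $g$ along all non-ground edges. For the ground edge of $v\in V$, bring its amount to $v$. Send a part of size at most $6x'_{v\bot}$ to the ground, and leave the rest, of size at most $6\xi_v$, at $v$. These shipments cost $O(\beta+U)$.

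Ship the remainders within $5r$ of a surviving group to that group as before. Buy one ground edge for each such group and empty the group into it. This costs $O(U)$.

Every other node has $t=10^{-3}$. Let $\nu'$ consist of the remainders of these nodes and the amounts left at ground edges. Contraction does not increase distances. So by Lemma 14(a), $|\nu'|$ has mass at most $1/4+12\epsilon_0\le1/3$ on every $\delta$-ball of radius $10^{-6}$.

Finally, subtract an integer from the total flow on each bought edge, so that at most $1/2$ remains. This changes only the integer vector. We obtain (8) with $\|v'\|=O(\beta+U)$.

*Bounding $U$.* Let $\ell_v$ be the length of the part of the ground edge of $v$ that is counted in $U$. Then $U\le2\beta+\sum_v\xi_v\ell_v$.

Consider $F$ without the ground edges bought at the end. Every point counted in $U$ is within $\delta_F$-distance $14r'$ of the root of a node of radius $r'$, or of a fixed root of a surviving group, with $r'=10^{-3}$. For the latter case, apply Lemma 13(c) with $s=r'/10$. These values $r'$ sum to $O(U)$.

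Thus each $v$ with $\ell_v>0$ has such a root, with $\ell_v\le14r'$ and $\delta_F(v,\text{root})\le14r'<1/4$. The points $v$ with $\delta(v,\text{root})\le1/2$ have $\xi$-mass at most $2\epsilon_0$ per root. They contribute $O(\epsilon_0U)$.

For every other such $v$, the path to its root contains length at least $1/4$ of $F$ within distance $1/2$ of $v$. Each point of $F$ has $\xi$-mass at most $2\epsilon_0$ within distance $1/2$. So these points $v$ have total $\xi$-mass at most $8\epsilon_0\,\mathrm{len}(F)=O(\epsilon_0U)$.

Hence $U\le2\beta+O(\epsilon_0U)$. For small enough $\epsilon_0$ this gives $U\le4\beta$. ∎

*Proof of Theorem 7.* Let $T$ come from (8), and let $z,\nu$ be as in the statement. The integer vector $T-z$ is within $O(\beta)$ of $\nu-\nu'$ in $\|\cdot\|$.

Apply Lemma 2 to $T-z$ and to $z-T$, with $\chi\equiv s=10^{-6}/3$ and $\mu=|\nu-\nu'|$. This gives $M_s(T-z)+M_s(z-T)=O(\beta)$. Splitting a test function into its positive and negative parts gives $\|T-z\|_s=O(\beta)$. Hence $\|T-z\|\le\|T-z\|_s/s=O(\beta)$. ∎

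## 6 Open Problem

Our proof uses uniform capacities in an essential way, since Lemma 6 moves tokens freely from one place to another. Does $k$-means with non-uniform hard capacities admit a constant-factor approximation? It would also be interesting to obtain a small ratio for equal-size $k$-means, and to extend the result from ordered norms to all monotone symmetric norms.
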